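\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cm}{\mathsf{m}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Borel--Cantelli lemma and accessibility]{The dynamical Borel--Cantelli lemma and the waiting time problem for accessible partially hyperbolic systems}
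\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider volume preserving $C^{1+\alpha}$ partially hyperbolic diffeomorphisms whose center is one-dimensional or, more generally, nearly conformal. We prove that if such a map is accessible, then every sequence of balls with divergent sum of volumes is strongly Borel--Cantelli, with a power saving error term. The centers and the radii are arbitrary. It follows that at every point the waiting time for a small ball is the inverse of its volume, up to logarithmic factors. No rate of mixing is assumed, and the theorem covers maps whose correlations do not decay superpolynomially. Essential accessibility is not sufficient.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ preserve a probability measure $\mu$, and let $A_n$ be sets with $\sum\mu(A_n)=\infty$. Put
\[
S_N(x)=\sum_{n=1}^N1_{A_n}(f^nx),\qquad E_N=\sum_{n=1}^N\mu(A_n).
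\]
The sequence is called Borel--Cantelli (BC) if $S_N\to\infty$ almost everywhere, and strongly Borel--Cantelli (SBC) if $S_N/E_N\to1$ almost everywhere. Independent events have both properties. In a deterministic system some restriction on the sets is necessary, and the natural choice is to take balls.

A second way to ask how fast orbits reach small sets uses the waiting time $\tau_A(x)=\min\{n\ge1:f^nx\in A\}$. For a smooth measure in dimension $d$ one expects
\begin{equation}\label{loglaw}
\lim_{r\to0}\frac{\log\tau_{B(y,r)}(x)}{-\log r}=d\qquad\text{for a.e. }x.
\end{equation}
Galatolo and Kim \cite{GK} showed that \eqref{loglaw} holds if all decreasing sequences of balls centered at $y$ are SBC, and they proved partial converses; see \cite{BaP} for a recent extension.

Qualitative chaos does not give these properties. They can fail for analytic mixing maps \cite{F} and for skew products with polynomial decay of correlations \cite{GRS}. In systems with some hyperbolicity, the usual way to obtain them is from fast mixing. This is so for expanding maps of the interval \cite{Ph}, for Gibbs measures \cite{CK}, and for the general criteria in \cite{G07,HNPV,DFL}. The closest result to ours is due to Dolgopyat \cite{Dol}. He proved the SBC property for balls in partially hyperbolic systems with a smooth invariant measure, assuming that unstable leaves equidistribute exponentially fast. In particular, every sequence of balls is SBC for a volume preserving Anosov diffeomorphism.

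Ergodicity of a partially hyperbolic map, on the other hand, follows from a geometric condition. The map is \emph{accessible} if any two points can be joined by a path made of stable and unstable segments. After the work of Brin and Pesin \cite{BP}, Grayson, Pugh and Shub \cite{GPS} and Pugh and Shub \cite{PS}, Burns and Wilkinson \cite{BW} proved that accessibility and center bunching imply the K-property. (For recent announcements without bunching, see the discussion in \cite{X}.) These theorems give no rate. Rates are known for particular classes, for instance near time-one maps of generic smooth three-dimensional Anosov flows \cite{TZ}, where the general question is also discussed.

We show that accessibility gives the Borel--Cantelli lemma directly, for all sequences of balls, when the center is one-dimensional or nearly conformal (Theorem~\ref{main} and Corollary~\ref{sbc}). It also gives \eqref{loglaw} at every point (Corollary~\ref{wait}). This applies to an open and dense set of volume preserving partially hyperbolic maps with one-dimensional center, and to all volume preserving partially hyperbolic $C^{1+\alpha}$ maps of closed hyperbolic $3$-manifolds. We need neither a center foliation nor information on the center Lyapunov exponents. The result cannot be deduced from exponential or superpolynomial mixing, since some of the maps it covers do not mix that fast (Proposition~\ref{slow}).

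The proof is a Hopf argument at a fixed scale $\rho$. Let $G$ be any bounded function. We show that, for all but $\rho^{-d+\delta}$ times $k$, the averages of $G\circ f^{-k}$ over all sets of a certain shape are close to $\int G\,d\mu$. These sets have size $\rho$ along the center and are slightly larger in the other directions. The exceptional times are too few to matter for balls of volume about $\rho^d$. The idea of carrying local averages along stable and unstable leaves comes from \cite{GPS,PS,BW}, where it is applied to density points of invariant sets. Here the function is not invariant, and the difficulty is to reach the exact exponent $d$ even though the center derivative may shrink the sets by a power of $\rho$. We show that if it can do so, then it can also be used to enlarge them.

Section~\ref{s:results} contains the statements. Sections~\ref{s:gauss}--\ref{s:hopf} contain the Hopf argument, and Section~\ref{s:proof} applies it to balls. Section~\ref{s:ex} gives two examples.

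\section{Accessibility implies Borel--Cantelli and waiting time}\label{s:results}

Let $M$ be a closed connected Riemannian manifold of dimension $d$, and let $\mu$ be a probability measure with a smooth positive density. Let $f$ be a $C^{1+\alpha}$ diffeomorphism preserving $\mu$, with $0<\alpha\le1$. For a linear isomorphism $T$ we write $\cm(T)=\|T^{-1}\|^{-1}$ and $e(T)=\|T\|/\cm(T)$.

We assume that $f$ is partially hyperbolic. This means that there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and a number $\lambda>0$ such that, at every point,
\[
\|Df|E^s\|\le e^{-\lambda}\min\{1,\cm(Df|E^c)\},\qquad
\cm(Df|E^u)\ge e^{\lambda}\max\{1,\|Df|E^c\|\}.
\]
Let $\Lambda\ge\sup\|Df^{\pm1}\|$, and fix $\theta\in(0,\alpha]$ with $\theta<\lambda/\log\Lambda$. We use the following standard facts; see \cite{BP,PSW} for (a), and \cite{BP,PeS} and \cite[Chapter 11]{BDV} for (b).

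\begin{fact}\label{fact}
(a) The three bundles are $\theta$-H\"older. The bundles $E^s$ and $E^u$ are tangent to invariant continuous foliations $\cW^s$ and $\cW^u$ with $C^1$ leaves.

(b) In a small foliation box of $\cW^s$ or $\cW^u$, the conditional measure of $\mu$ on almost every plaque has a positive density with respect to leaf volume. The logarithm of this density is $\theta$-H\"older along the plaque, with a uniform constant.
\end{fact}

An \emph{$su$-path} is a finite sequence of points, its \emph{vertices}, in which any two consecutive points lie on one stable leaf or on one unstable leaf. Such a pair is a \emph{leg}, and its length is the distance in the leaf. The map is \emph{accessible} if any two points are joined by an $su$-path. We fix the constants
\begin{equation}\label{const}
\kappa=\frac{\theta}{20},\quad K=2+\frac{3\log\Lambda}{\lambda},\quad
\gamma=\frac{\kappa}{2d},\quad \epsilon=\frac{\kappa}{16dK},\quad b=\frac{\lambda\epsilon}{4}.
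\end{equation}

\begin{definition}
The center is \emph{nearly conformal} if $e(Df|E^c_x)\le e^{b}$ for every $x$.
\end{definition}

This always holds when $\dim E^c=1$. It also holds in a $C^1$ neighborhood of any partially hyperbolic map that is conformal on $E^c$. The numerical values in \eqref{const} are not optimized.

\begin{theorem}\label{main}
Let $f$ be accessible, with nearly conformal center. There are $C,\delta>0$ such that for every finite set $I\subset\mathbb Z$ and all balls $B_n$, $n\in I$,
\[
\int\Big|\sum_{n\in I}\big(1_{B_n}\circ f^n-\mu(B_n)\big)\Big|\,d\mu
\le C\Big(\sum_{n\in I}\mu(B_n)\Big)^{1-\delta}.
\]
The balls may be taken in any fixed smooth Riemannian metric.
\end{theorem}

The proof is completed in Section~\ref{s:proof}. In the next two corollaries $f$ is as in the theorem.

\begin{corollary}\label{sbc}
Every sequence of balls $B_n$ with $\sum\mu(B_n)=\infty$ is SBC. More precisely,
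\[
S_N(x)=E_N+O_x\big(E_N^{1-\delta/4}\big)\qquad\text{for a.e. }x.
\]
\end{corollary}

\begin{proof}
Let $N_j$ be the first $N$ with $E_N\ge j^{4/\delta}$. By Theorem~\ref{main}, the set where $|S_{N_j}-E_{N_j}|>E_{N_j}^{1-\delta/2}$ has measure $O(j^{-2})$. Almost every point therefore lies in only finitely many of these sets. Since $S_N$ is nondecreasing and $E_{N_{j+1}}-E_{N_j}=O(E_{N_j}^{1-\delta/4})$, the estimate extends to all $N$.
\end{proof}

\begin{corollary}\label{wait}
For every ball $B$ and every $s\ge2$ we have $\mu\{\tau_B>s/\mu(B)\}\le Cs^{-\delta}$. For every $y$, almost every $x$ and all small $r$,
\[
C^{-1}r^{-d}|\log r|^{-2}\le\tau_{B(y,r)}(x)\le Cr^{-d}|\log r|^{2/\delta}.
\]
In particular, \eqref{loglaw} holds at every $y$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} with $B_n=B$ for $1\le n\le N=\lfloor s/\mu(B)\rfloor$. On $\{\tau_B>N\}$ the integrand equals $N\mu(B)\ge s/2$, and the first bound follows. In the other direction, $\mu\{\tau_B\le N\}\le N\mu(B)$ for every $N$. Now use the convergent case of the Borel--Cantelli lemma along $r=2^{-k}$, and the monotonicity of $\tau_{B(y,r)}$ in $r$.
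\end{proof}

\begin{corollary}
The conclusions above hold for the following maps.
\begin{enumerate}
\item A $C^r$ open and dense set of the volume preserving partially hyperbolic $C^r$ diffeomorphisms with one-dimensional center, for $r\ge2$.
\item Every volume preserving partially hyperbolic $C^{1+\alpha}$ diffeomorphism of a closed hyperbolic $3$-manifold.
\item Every volume preserving $C^{1+\alpha}$ diffeomorphism sufficiently $C^1$-close to a $C^1$-stably accessible map that is conformal on its center.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), accessibility holds on an open and dense set by \cite{HHU}. In (2), it holds by \cite[Theorem B]{FP}, since every point is nonwandering. In (3), the constants $\lambda,\Lambda,\theta$ can be chosen uniformly in a $C^1$ neighborhood, and $E^c$ depends continuously on the map.
\end{proof}

Case (3) includes the perturbations of the time-one map of a smooth volume preserving Anosov flow, in any dimension, whose strong foliations are not jointly integrable \cite{BPW}.

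\section{Gaussian averages and unstable plaques}\label{s:gauss}

Until the end of Section~\ref{s:proof}, $f$ is as in Theorem~\ref{main}. Constants $C$, and the meaning of ``small'', depend only on $f$ and the fixed data above, unless we say otherwise. Distances between measures are in total variation. We write $c=\dim E^c$ and $d_u=\dim E^u$.

A \emph{block covariance} at $x$ is a triple $V=(V^s,V^c,V^u)$ of positive operators on the three subspaces of $T_xM$. Let $\cN(v,V)$ be the Gaussian measure on $T_xM$ with mean $v$ whose three components are independent and have these covariances. Put
\[
\Gamma(x,V)=(\exp_x)_*\cN(0,V).
\]
The \emph{widths} of $V$ are the square roots of its eigenvalues, and $\vol V$ is their product. We call $V$ \emph{$\sigma$-regular} if all its widths lie in $[\sigma,\sigma^{1-3\kappa}]$. If $L$ is linear, $L_*V$ is the covariance of the image measure. We use three elementary facts about Gaussians.
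\begin{itemize}
\item Covariances add under convolution.
\item $\|\cN(v,V)-\cN(0,V)\|\le C|V^{-1/2}v|$.
\item If $V\le V'$, then $\cN(0,V)\le(\vol V'/\vol V)\,\cN(0,V')$.
\end{itemize}

For $y=\exp_xv$ near $x$, Fact~\ref{fact}(a) gives a linear map $P_{xy}:T_xM\to T_yM$ that takes each of the three subspaces isometrically onto the corresponding one and satisfies $\|P_{xy}-D_v\exp_x\|\le C|v|^\theta$.

\begin{lemma}\label{move}
Let $\sigma$ be small and let $V$ be $\sigma$-regular at $x$.

(i) For fixed $q\in\mathbb Z$, $\|f^q_*\Gamma(x,V)-\Gamma(f^qx,(Df^q)_*V)\|\le C_q\sigma^{\theta/2}$.

(ii) If $y=\exp_xv$ and $|v|\le\sigma^{1-3\kappa}$, then
\[
\|(\exp_x)_*\cN(v,V)-\Gamma(y,(P_{xy})_*V)\|\le C\sigma^{\theta/2}.
\]
\end{lemma}

\begin{proof}
Put $R=|\log\sigma|$. In both cases we compare $\cN(0,V)$ with its image under a map $\Psi$ fixing $0$. This map is $(Df^q)^{-1}\exp_{f^qx}^{-1}f^q\exp_x$ in (i), and $P_{xy}^{-1}\exp_y^{-1}\exp_x(v+\cdot)$ in (ii). On the set $\{|V^{-1/2}w|\le R\}$ we have $\|D\Psi-I\|\le C(R\sigma^{1-3\kappa})^\theta$. Hence $V^{-1/2}\Psi V^{1/2}$ has derivative within $CR\sigma^{\theta-6\kappa}$ of the identity on the ball of radius $R$. By the change of variables formula, it changes the standard Gaussian density there by a factor $1+O(R^3\sigma^{\theta-6\kappa})$. The Gaussian mass outside the ball is $O(\sigma)$, and $\theta-6\kappa>\theta/2$.
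\end{proof}

\begin{definition}
Let $T:\mathbb R^c\to E^c_x$ be an isomorphism with $\|T\|=t$. Put
\[
V(T)=\big(t^{2(1-\kappa)}I,\ TT^*,\ t^{2(1-\kappa)}I\big),\qquad \nu(x,T)=\Gamma(x,V(T)).
\]
We call $\nu(x,T)$ a \emph{packet}. If $T$ is $t$ times an isometry, we write $V(t)$ and $\nu(x,t)$.
\end{definition}

If $t$ is small and $e(T)\le t^{-\kappa}$, then $V(T)$ is $\cm(T)$-regular. It remains so if its stable and unstable widths are changed by bounded factors. Since $d-c\ge2$,
\begin{equation}\label{fat}
\vol V(t)\ge t^{d-2\kappa}.
\end{equation}

\begin{lemma}\label{mix}
Let $t$ be small.

(i) Let $V$ be a covariance on $T_xM$ with $V(t)\le V\le Ct^{2(1-\kappa)}I$. Then $(\exp_x)_*\cN(0,V)$ is within $O(t^{\theta/2})$ of $\int\nu(\exp_xv,t)\,d\cN(0,V-V(t))(v)$.

(ii) The measure $\mu$ is within $O(t^{\theta/2})$ of an average of the packets $\nu(y,t)$, $y\in M$.

(iii) If $0\le h\le1$, then for every $N$,
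\[
\iint h\,d\nu(x,t)\,d\mu(x)\le C|\log t|^d\int h\,d\mu+C_Nt^N .
\]
\end{lemma}

\begin{proof}
(i) Write $\cN(0,V)=\cN(0,V-V(t))*\cN(0,V(t))$. Apply Lemma~\ref{move}(ii) for $|v|\le t^{1-3\kappa}$. The remaining $v$ have total mass $O(t)$.

(ii) Take $V=a^2I$ with $a=Ct^{1-\kappa}$ and $C$ large. The geodesic flow preserves Liouville measure and speed. So the average of $(\exp_x)_*\cN(0,a^2I)$ with respect to Riemannian volume is Riemannian volume. The average with respect to $\mu$ is therefore within $O(a)$ of $\mu$. Now use (i).

(iii) Let $R=|\log t|$ and $O_x(R)=\exp_x\{|V(t)^{-1/2}v|\le R\}$. Up to mass $O(t^N)$, the packet $\nu(x,t)$ is carried by $O_x(R)$ and has density at most $C/\vol V(t)$ there. The bundles are $\theta$-H\"older and $(Rt^{1-\kappa})^{1+\theta}\le t$. Hence $y\in O_x(R)$ implies $x\in O_y(CR)$, and this last set has measure at most $CR^d\vol V(t)$. Fubini's theorem gives the claim.
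\end{proof}

We next compare averages along unstable leaves with flat averages. Use $\exp_x$ as a chart, with coordinates $v=(u,z)\in E^u_x\times(E^s_x\oplus E^c_x)$. Normalize Lebesgue measure $dv$ so that $\mu$ has density $1+O(|v|)$. For small $\ell$ and $|z|\le\ell$, the local unstable leaf through $(0,z)$ is a graph over $\{|u|\le\ell\}$ with slope $O(\ell^\theta)$. We call these graphs \emph{plaques} and denote their union by $\cU(x,\ell)$. It contains $\{|u|\le\ell,\ |z|\le\ell/2\}$.

For a function $F$ on $T_xM$, let $\Pi F$ be its conditional expectation on plaques with respect to $\mu$, extended by $0$ outside $\cU(x,\ell)$. Let $\overline F(u,z)$ be the Lebesgue average of $F(\cdot,z)$ over the ball of radius $\ell$ when $|u|\le\ell$, and $0$ otherwise. Put $\osc_aF(v)=\sup_{|w|\le a}|F(v+w)-F(v)|$.

\begin{lemma}\label{flat}
$\displaystyle\int_{\cU(x,\ell)}|\Pi F-\overline F|\,d\mu\le C\int\big(\ell^\theta|F|+\osc_{C\ell^{1+\theta}}F\big)\,dv$.
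\end{lemma}

\begin{proof}
By Fact~\ref{fact}(b), the conditional measure of a plaque projects to normalized Lebesgue measure on $\{|u|\le\ell\}$, up to a factor $1+O(\ell^\theta)$. Along the plaque through $(u,z)$, the second coordinate stays within $C\ell^{1+\theta}$ of $z$. So $|\Pi F-\overline F|(u,z)$ is at most the average over $|u'|\le\ell$ of $C(\ell^\theta|F|+\osc_{C\ell^{1+\theta}}F)(u',z)$. Integrate this bound.
\end{proof}

\section{Quiet times}\label{s:quiet}

Fix a measurable function $G$ with $|G|\le1$ and $\int G\,d\mu=0$, and put $g_k=G\circ f^{-k}$. Fix also a small number $\rho$. Every regularity parameter $\sigma$ used below lies in
\[
\cJ=\big[\rho^{4K},\,\rho^{1/(4K^2)}\big].
\]
A quantity is \emph{negligible} if it is at most $C\rho^{\delta}$ in absolute value, where $C,\delta>0$ depend only on $f$. In particular they do not depend on $G$, on $\rho$, or on the points and times involved. We write $\approx$ for equality up to a negligible error. A sum of $O(|\log\rho|)$ errors with a common negligible bound is negligible.

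The next lemma allows us to change the stable or unstable block of a Gaussian. The price is a function $D_k$ whose total size over all times is logarithmic. The proof is a quantitative form of the classical argument that invariant functions are measurable with respect to the remote past \cite{RS}.

\begin{lemma}\label{reset}
There are functions $D_k:M\to[0,4]$, $k\in\mathbb Z$, with
\[
\sum_k\|D_k\|_{L^2}^2\le C|\log\rho|
\]
and with the following property. Let $\sigma\in\cJ$. Let $V,V'$ be $\sigma$-regular at $x$ and differ only in the unstable block, or only in the stable block. Then, up to a negligible error,
\[
\Big|\int g_k\,d\Gamma(x,V)-\int g_k\,d\Gamma(x,V')\Big|\le\int D_k\,d\big(\Gamma(x,V)+\Gamma(x,V')\big).
\]
\end{lemma}

\begin{proof}
We treat the unstable block. The stable block is treated in the same way with $f^{-1}$, and $D_k$ is the sum of the two resulting functions.

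Put $\zeta=\rho^{4K+1}$. Using grids in finitely many charts, choose a finite partition $\cP$ into sets of diameter at most $\zeta$, such that the $a$-neighborhood of $\partial\cP$ has measure at most $Ca/\zeta$ for all $a>0$. Let $\cF_j$ be the $\sigma$-algebra generated by the partitions $f^i\cP$, $i\ge j$. Let $Y$ be the set of $y$ such that $f^{-i}y$ is within $e^{-\lambda i}$ of $\partial\cP$ for some $i\ge p$. We can choose the integer $p\le C|\log\rho|$ so that $\mu(Y)\le\rho^{4Kd+1}$.

Put $h_k=\EE(g_k|\cF_p)$, choosing a version with $|h_k|\le1$ that is a function of the $\cP$-itinerary. Unstable leaves contract under $f^{-1}$. So if $y\notin Y$, then $h_k$ is constant on the unstable disc of radius $1$ around $y$. Define
\[
D_k^u=|\EE(g_k-h_k|\cP)|\le2 .
\]
The numbers $a_j=\|\EE(G|\cF_j)\|_2^2$ are nonincreasing in $j$ and lie in $[0,1]$. Since $\cP\subset\cF_0$, $\cF_p\subset\cF_0$ and $f^{-k}\cF_j=\cF_{j-k}$,
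\[
\|D_k^u\|_2^2\le\|\EE(g_k|\cF_0)-\EE(g_k|\cF_p)\|_2^2=a_{-k}-a_{p-k}.
\]
The sum over $k$ telescopes and is at most $p$.

Let $\ell=\sigma^{1-4\kappa}$ and $\cU=\cU(x,\ell)$, and let $F$ be the Lebesgue density of $\cN(0,V)$. Then $\Gamma(x,V)$ is at negligible distance from $F1_\cU\,\mu$. Also $\int\osc_aF\,dv\le Ca/\sigma$ for $a\le C\sigma$. Since $\zeta/\sigma\le\rho$, the function $F1_\cU$ is at negligible $L^1$ distance from its conditional expectation on $\cP$. Hence
\[
\Big|\int_\cU(g_k-h_k)F\,d\mu\Big|\le\int D_k^u\,d\Gamma(x,V)+\text{negligible}.
\]
The function $h_k$ is constant on each plaque not contained in $Y$, and $\int_{Y\cap\cU}F\,d\mu\le C\sigma^{-d}\mu(Y)\le C\rho$. Moreover $\ell^{1+\theta}/\sigma\le\sigma^{\theta/2}$. Lemma~\ref{flat} therefore gives
\[
\int_\cU h_kF\,d\mu\approx\int_\cU h_k\,\Pi F\,d\mu\approx\int_\cU h_k\overline F\,d\mu .
\]
Up to a factor $1+O(\sigma)$ coming from the Gaussian tail, $\overline F$ does not depend on the unstable block. So the last integral is the same for $V$ and $V'$, up to a negligible error.
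\end{proof}

\begin{definition}
Put $\eta=\rho^{d-\kappa/2}$. A time $k$ is \emph{quiet} for $\rho$ if $\|D_j\|_2^2\le\eta$ whenever $|j-k|\le\log^2\rho$.
\end{definition}

By Lemma~\ref{reset},
\begin{equation}\label{count}
\#\{k\in\mathbb Z:\ k\text{ is not quiet for }\rho\}\le C|\log\rho|^3/\eta\le\rho^{-d+\kappa/3}.
\end{equation}
Suppose that $\|D_j\|_2^2\le\eta$ and that $V$ is $\sigma$-regular with $\sigma\in\cJ$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\int D_j\,d\Gamma(x,V)\le C(\eta/\vol V)^{1/2}+C\rho .
\end{equation}
Write $W_j(x,s)=\int D_j\,d\nu(x,s)$. We have $d-\kappa/2-(1+\gamma)(d-2\kappa)\ge\kappa$. So \eqref{fat} and \eqref{cs} give, for such $j$,
\begin{equation}\label{Wall}
W_j(x,s)\le C\rho^{\kappa/2}\qquad\text{for all }x\in M\text{ and all }s\in\cJ\text{ with }s\ge\rho^{1+\gamma}.
\end{equation}

\section{Averages at quiet times}\label{s:hopf}

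We keep the notation of the previous section, and put
\[
A_j(x,T)=\int g_j\,d\nu(x,T),\qquad \dev_j(t)=\sup_x|A_j(x,t)|.
\]
This section proves the following statement.

\begin{proposition}\label{key}
If $k$ is quiet for $\rho$, then $\dev_k(\rho)$ is negligible.
\end{proposition}

There are two cases. We call the center \emph{neutral} if $\cm(Df^n|E^c_x)$ is bounded over all $x\in M$ and $n\in\mathbb Z$. Near conformality gives $e(Df^n|E^c)\le e^{b|n|}$. Using both $n$ and $-n$, we see that a neutral center satisfies
\begin{equation}\label{neutral}
C^{-1}e^{-b|n|}\le\cm(Df^n|E^c)\le\|Df^n|E^c\|\le Ce^{b|n|}.
\end{equation}

We first move a packet along one leg. For an interval $J\subset\cJ$, put
\[
W_j^*(x,J)=\sup\big\{W_{j+i}(f^ix,s):\ |i|\le6|\log\rho|/\lambda,\ s\in J\big\}.
\]

\begin{lemma}\label{leg}
For each $L$ there is $C_L\ge1$ such that, for each fixed $C_0$, the following holds when $\rho$ is small. Let $(x,x')$ be a leg of length at most $L$. Let $T:\mathbb R^c\to E^c_x$ satisfy $e(T)\le C_0$ and $t=\|T\|\in[\rho^2,\rho^{1/(3K)}]$. Put $J=[t^K,t^{1/K}]$, or $J=[t^{1+2\epsilon},t^{1-2\epsilon}]$ if the center is neutral. Then there is $H:E^c_x\to E^c_{x'}$ with $\|H^{\pm1}\|\le C_L$ such that, up to a negligible error,
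\[
|A_j(x,T)-A_j(x',HT)|\le\rho^{-\kappa/8}\big(W_j^*(x,J)+W_j^*(x',J)\big).
\]
\end{lemma}

\begin{proof}
By symmetry we may assume that the leg is stable. Put $x_i=f^ix$, $x_i'=f^ix'$ and $T_i=Df^i\,T$. Let $d_i\le Le^{-\lambda i}$ be the leaf distance from $x_i$ to $x_i'$. Let $n$ be the first $i\ge0$ with $d_i\le\|T_i\|$.

\emph{Step 1: sizes.} By partial hyperbolicity and continuity, $d_{i+1}\le e^{-\lambda/2}\cm(Df|E^c_{x_i})\,d_i$ as soon as $d_i$ is small. Hence $d_i/\|T_i\|\le Ce^{-\lambda i/2}/t$, and $n\le3|\log t|/\lambda$. For $i\le n$ it follows that $\|T_i\|\ge t\Lambda^{-n}\ge t^{K-1}$. For $i<n$ we have
\[
\|T_i\|\le\min\{Le^{-\lambda i},t\Lambda^i\}\le Ct^{\lambda/(\lambda+\log\Lambda)}\le Ct^{1/(K-1)},
\]
and the same bound holds for $i=n$ with a larger $C$. If the center is neutral, \eqref{neutral} gives $t^{1+\epsilon}\le\|T_i\|\le t^{1-\epsilon}$. In both cases every fixed multiple of $\|T_i\|$ lies in $J$ when $\rho$ is small. Also $e(T_i)\le C_0e^{bn}\le C_0t^{-3\epsilon/4}$.

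\emph{Step 2: the map $H$.} This is the usual construction of holonomies for a fiber bunched cocycle, as in \cite{ASV}. In this step all derivatives are restricted to $E^c$. Let $P_i:E^c_{x_i}\to E^c_{x_i'}$ be an isometry, equal to $P_{x_ix_i'}$ when the two points are close. Put $H_i=(Df^i_{x'})^{-1}P_iDf^i_x$. H\"older continuity gives
\[
\|(Df_{x_i'})^{-1}P_{i+1}Df_{x_i}-P_i\|\le Ce^{-\theta\lambda i},
\]
and also
\[
\|(Df^i_{x'})^{-1}\|\,\|Df^i_x\|\le\prod_{l<i}\frac{\|Df_{x_l}\|}{\cm(Df_{x_l'})}\le Ce^{bi}.
\]
Thus $\|H_{i+1}-H_i\|\le Ce^{(b-\theta\lambda)i}$, which is summable. The same holds for the inverses. So $H=H_n$ satisfies $\|H^{\pm1}\|\le C_L$, with $C_L$ independent of $C_0$.

Put $T_i'=Df^i\,HT$, so that $T_n'=P_nT_n$. The same estimate for the leg $(x_i,x_i')$ shows that $T_i'$ is the composition of $T_i$ with a map whose norm and inverse norm are at most $C_L$. Hence Step 1 applies to $T_i'$ as well, up to constant factors. In particular $e(T_i)$ and $e(T_i')$ are at most $t^{-\epsilon}$. Since $\epsilon\le\kappa/K$, the covariances $V(T_i)$ and $V(T_i')$ are regular, with parameters in $\cJ$.

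\emph{Step 3: one iterate.} We have $g_{j+i+1}\circ f=g_{j+i}$. By Lemma~\ref{move}(i),
\[
A_{j+i}(x_i,T_i)\approx\int g_{j+i+1}\,d\Gamma\big(x_{i+1},Df_*V(T_i)\big).
\]
The covariance $Df_*V(T_i)$ has the same center block as $V(T_{i+1})$, and its other widths are comparable to $\|T_{i+1}\|^{1-\kappa}$. We pass from one to the other by two applications of Lemma~\ref{reset}. The three Gaussians involved are at most $Ct^{-\epsilon d}\nu(x_{i+1},s)$, where $s=C\|T_{i+1}\|\in J$. Therefore, up to a negligible error,
\[
|A_{j+i}(x_i,T_i)-A_{j+i+1}(x_{i+1},T_{i+1})|\le Ct^{-\epsilon d}\,W_j^*(x,J).
\]
The same holds along the orbit of $x'$. We sum over $i<n$ and note that $Cnt^{-\epsilon d}\le C|\log\rho|\rho^{-\kappa/16}\le\rho^{-\kappa/8}$.

\emph{Step 4: the two packets meet.} Write $x_n'=\exp_{x_n}v$. Then $|v|\le\|T_n\|$. Since the two points lie on one local stable leaf, the center and unstable components of $v$ are $O(\|T_n\|^{1+\theta})$. Hence
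\[
|V(T_n)^{-1/2}v|\le C\big(\|T_n\|^{\kappa}+\|T_n\|^{\theta-\kappa}\big),
\]
which is negligible. Lemma~\ref{move}(ii) now gives $A_{j+n}(x_n,T_n)\approx A_{j+n}(x_n',T_n')$.
\end{proof}

We use accessibility in the following form. Part (i) is well known; compare \cite{W}.

\begin{lemma}\label{paths}
(i) There are $n_0$ and $L$ such that any two points are joined by an $su$-path with at most $n_0$ legs, each of length at most $L$.

(ii) For every nonempty open set $U$ there is $C_U$ with the following property. For each Borel set $Z$ there is a set $Z'$ with $\mu(Z')\le C_U\mu(Z)$ such that every $y\notin Z'$ is joined to a point of $U$ by an $su$-path with at most $n_0$ legs, each of length at most $L+1$, and with no vertex in $Z$.
\end{lemma}

\begin{proof}
(i) Fix a base point. The set of points reached from it with at most $n$ legs of length at most $n$ is compact. By Baire's theorem one of these sets contains a nonempty open set $O$. Every point is joined to $O$. By continuity of the foliations, all nearby points are joined to $O$ with the same number of legs and with bounded lengths. Compactness finishes the proof.

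(ii) Consider a leg $(x_0,x_1)$ of length at most $L$ in the foliation $\cW$, and a neighborhood $O_1$ of $x_1$. Let $\cW(y)$ be the leaf ball of radius $L+1$ around $y$. There are a neighborhood $O_0$ of $x_0$ and $a>0$ such that $\cW(y)\cap O_1$ has leaf volume at least $a$ for all $y\in O_0$. For any Borel set $Z_1$, Fact~\ref{fact}(b) gives
\[
\int\operatorname{leafvol}(\cW(y)\cap Z_1)\,d\mu(y)\le C\mu(Z_1);
\]
to see this, shrink the leaf balls into small foliation boxes by a fixed iterate of $f$ or $f^{-1}$. So, outside a set of measure at most $C\mu(Z_1)/a$, every $y\in O_0$ has a leg ending in $O_1\setminus Z_1$.

Given $x$, choose by (i) a path from $x$ into $U$. Apply the above to its legs in reverse order, adding $Z$ to the exceptional set at each vertex. This proves the claim for $y$ in a neighborhood of $x$ that does not depend on $Z$. Finitely many such neighborhoods cover $M$.
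\end{proof}

Put $C_1=C_{L+1}^{n_0}$. It bounds the total distortion produced by Lemma~\ref{leg} along any of these paths, and it does not depend on $U$. From now on $k$ is quiet and $|j-k|\le\frac12\log^2\rho$.

\begin{lemma}\label{harnack}
Let $t\in[\rho^{1/(2K)},2\rho^{1/(2K)}]$, or let $t=\rho$ and the center be neutral. Then $\dev_j(t)$ is negligible.
\end{lemma}

\begin{proof}
Put $\omega(s)=\sup_xA_j(x,s)-\inf_xA_j(x,s)$, and let $s\in[t^{1+\gamma/3},t]$. Apply Lemma~\ref{leg} along a path given by Lemma~\ref{paths}(i), starting with $\nu(x,s)$. All the intervals $J$ that occur lie above $\rho^{1+\gamma}$. For the first range of $t$ this holds because $(s/C_1)^K\ge\rho$. In the neutral case with $t=\rho$ it holds because $(1+\gamma/3)(1+2\epsilon)<1+\gamma$. So \eqref{Wall} applies at every vertex. We conclude that for all $x,x'$ there is $T$ with
\[
A_j(x,s)\approx A_j(x',T),\qquad s/C_1\le\cm(T)\le\|T\|\le C_1s.
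\]

Let $s'=s/(2C_1)$. Both $V(T)-V(s')$ and $V(s)-V(s')$ lie between $C^{-1}V(s)$ and $CV(s)$. The two centered Gaussians with these covariances therefore dominate a common measure of mass $p_0>0$, where $p_0$ depends only on $f$. By Lemma~\ref{mix}(i), $A_j(x',T)$ and $A_j(x',s)$ are, up to negligible errors, the integrals of $v\mapsto A_j(\exp_{x'}v,s')$ against these two Gaussians. Hence
\[
\omega(s)\le(1-p_0)\,\omega\big(s/(2C_1)\big)+\text{negligible}.
\]
Starting from $s=t$, this inequality can be iterated a number of times proportional to $|\log\rho|$. As $\omega\le2$, it follows that $\omega(t)$ is negligible. Finally, $\int g_j\,d\mu=0$, so Lemma~\ref{mix}(ii) shows that some average of $A_j(\cdot,t)$ is negligible.
\end{proof}

This proves Proposition~\ref{key} for a neutral center. In the other case, a packet of size $\rho$ may become too small along a leg for \eqref{Wall} to apply. We then follow only typical paths, and use them to reach a region where the center is expanded.

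\begin{lemma}\label{blow}
Suppose that the center is not neutral. There is $q\in\mathbb Z$, depending only on $f$, such that for $t\in[\rho,\rho^{1/(2K)}]$,
\[
\dev_j(t)\le\dev_{j+q}(2t)+\text{\rm negligible}.
\]
\end{lemma}

\begin{proof}
Choose $q$ and a nonempty open set $U$ such that $\cm(Df^q|E^c)\ge2C_1$ on $U$. Let $Z=\{y:W_j^*(y,\cJ)>\rho^{\kappa/4}\}$.

Jensen's inequality and Lemma~\ref{mix}(iii) give $\int W_{j+i}(\cdot,s)^2\,d\mu\le C|\log\rho|^d\eta$ for each $i$ and $s$ in the definition of $W_j^*$. Since $\nu(y,s)\le C\nu(y,s_1)$ for $s\le s_1\le2s$, it suffices to consider $O(|\log\rho|)$ values of $s$. By the invariance of $\mu$ and Chebyshev's inequality,
\[
\mu(Z)\le C|\log\rho|^{d+2}\rho^{d-\kappa}.
\]
Let $Z'$ be given by Lemma~\ref{paths}(ii). For any $x$, the set $\exp_x\{|V(t)^{-1/2}v|\le\rho^\gamma\}$ has measure at least $C^{-1}\rho^{\gamma d}t^{d-2\kappa}\ge C^{-1}\rho^{d-3\kappa/2}$. This exceeds $\mu(Z')$, so the set contains a point $y\notin Z'$. By Lemma~\ref{move}(ii), $A_j(x,t)\approx A_j(y,t)$.

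Join $y$ to a point $z\in U$ by a path with no vertex in $Z$. Lemma~\ref{leg} gives
\[
A_j(y,t)\approx A_j(z,T),\qquad t/C_1\le\cm(T)\le\|T\|\le C_1t.
\]
Now apply $f^q$, and restore the stable and unstable blocks as in Step 3 of that lemma. The Gaussians involved are at most $C\nu(f^qz,Ct)$, so the error is negligible by \eqref{Wall}. Thus
\[
A_j(z,T)\approx A_{j+q}(f^qz,Df^q\,T).
\]
Since $\cm(Df^q\,T)\ge2t$, we have $V(Df^q\,T)\ge V(2t)$. By Lemma~\ref{mix}(i), the right side is an average of values of $A_{j+q}(\cdot,2t)$, up to a negligible error.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
It remains to treat a center that is not neutral. Start with $j=k$ and $t=\rho$, and apply Lemma~\ref{blow} until $t$ enters $[\rho^{1/(2K)},2\rho^{1/(2K)}]$. This takes $O(|\log\rho|)$ steps, so $|j-k|\le\frac12\log^2\rho$ throughout. Then apply Lemma~\ref{harnack}.
\end{proof}

\section{From quiet times to balls}\label{s:proof}

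Let $B=B(x,r)$ be a small ball, and put $\ell=r^{1-\kappa}$. Using the plaques of $\cU(x,\ell)$, define
\[
\beta_B=\Pi1_B,\qquad \psi_B=1_B-\beta_B .
\]
Then $\int\beta_B\,d\mu=\mu(B)$ and $|\psi_B|\le1$, and $\psi_B$ has mean zero on almost every plaque. Moreover $0\le\beta_B\le C(r/\ell)^{d_u}\le Cr^\kappa$, and $\beta_B$ is supported in $\{|u|\le\ell,\ |z|\le Cr\}$.

The functions $\psi_B$ are controlled by unstable expansion alone, through estimates of the kind used in \cite{Dol}.

\begin{lemma}\label{orth}
If $B,B'$ have small radii $r,r'$, then for all $j\ge0$,
\[
\Big|\int\psi_B\cdot\psi_{B'}\circ f^j\,d\mu\Big|\le Ce^{-\kappa\lambda j/4}(r^d+r'^d).
\]
\end{lemma}

\begin{proof}
Suppose first that $r\ge e^{-\lambda j/2}$, and put $a=e^{-\lambda j}\le r^2$. The function $\psi_{B'}$ has mean zero on its plaques, and $f^{-j}$ maps them to sets of leaf diameter at most $a$. So the integral is at most the $L^1$ norm of the oscillation of $\psi_B$ on unstable discs of radius $a$. The contribution of $1_B$ to this norm is $O(ar^{d-1})$. The function $\beta_B$ oscillates only within distance $Ca$ of $\{|u|=\ell,\ |z|\le Cr\}$. Its contribution is at most $Ca\ell^{d_u-1}r^{d-d_u}(r/\ell)^{d_u}\le Car^{d-1}$. Since $a/r\le e^{-\lambda j/2}$, the claim follows.

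Now let $r<e^{-\lambda j/2}$. The integral is at most $C\min\{r^d,r'^d\}$. This suffices if $j$ is bounded, or if one radius exceeds $e^{\lambda j/4}$ times the other. So assume that $j$ is large and that $r'\le e^{\lambda j/4}r<e^{-\lambda j/4}$. The terms involving $\beta_B$ or $\beta_{B'}$ contribute at most $C(r^\kappa r'^d+r'^\kappa r^d)$, which is small enough.

It remains to bound $\mu(f^jB\cap B')$. Let $x'$ be the center of $B'$, and let $\ell_1=c_0\min\{e^{\lambda j}r,1\}$ with a small constant $c_0$. Then $r'/\ell_1\le Ce^{-\lambda j/4}$, and $B'\subset\cU(x',\ell_1)$. Every plaque of $\cU(x',\ell_1)$ that meets $f^jB$ is contained in $f^jB(x,2r)$. The conditional measure of $B'$ in a plaque is at most $Cr'/\ell_1$. Hence
\[
\mu(f^jB\cap B')\le Ce^{-\lambda j/4}\mu(B(x,2r))\le Ce^{-\lambda j/4}r^d. \qedhere
\]
\end{proof}

The functions $\beta_B$ are controlled at quiet times. Let $\rho(r)$ be the power of $2$ with $\rho(r)\le r^{1+\gamma/3}<2\rho(r)$.

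\begin{lemma}\label{beta}
There is $\delta_1>0$ such that, if $B$ has small radius $r$ and $k$ is quiet for $\rho=\rho(r)$, then $|\int g_k\beta_B\,d\mu|\le Cr^{d+\delta_1}$.
\end{lemma}

\begin{proof}
Let $F=1_B$ in the chart at the center $x$ of $B$. By Lemma~\ref{flat}, $\beta_B$ is within $Cr^{d+\theta/2}$ of $\overline F$ in $L^1$. A translation by $(u,z)$ changes $\overline F$ by at most $Cr^d(|u|/\ell+|z|/r)$ in $L^1$.

Let $V_0=(\rho^2I,\rho^2I,\rho^{2(1-\kappa)}I)$. Convolution with $\cN(0,V_0)$ changes $\overline F$ by at most $Cr^d(\rho/r)^{1-\kappa}$. So, up to $r^d$ times a negligible error, the measure $\beta_B\,\mu$ equals
\[
\int\overline F(v)\,(\exp_x)_*\cN(v,V_0)\,dv .
\]
Here $\int\overline F\,dv\le Cr^d$, and $|v|\le C\ell\le\rho^{1-3\kappa}$ on the support of $\overline F$. By Lemma~\ref{move}(ii), we may replace $(\exp_x)_*\cN(v,V_0)$ by $\Gamma(\exp_xv,V_0)$.

The covariances $V_0$ and $V(\rho)$ differ only in the stable block, and $\vol V(\rho)\ge\vol V_0\ge\rho^{d-\kappa}$. By \eqref{cs}, the corresponding integrals of $D_k$ are $O(\rho^{\kappa/4})$. Lemma~\ref{reset} and Proposition~\ref{key} now give
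\[
\int g_k\,d\Gamma(\exp_xv,V_0)\approx A_k(\exp_xv,\rho)\approx0 . \qedhere
\]
\end{proof}

\begin{proposition}\label{small}
Let $B_n$, $n\in I$, be finitely many balls with small radii $r_n$, and let $0\le a_n\le1$. Then
\[
\Big\|\sum a_n\big(1_{B_n}\circ f^n-\mu(B_n)\big)\Big\|_{L^1}
\le C\Big(1+\Big(\sum r_n^d\Big)^{1/2}+\sum r_n^{d+\delta_1}\Big).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{orth}, $\|\sum a_n\psi_{B_n}\circ f^n\|_2^2\le C\sum r_n^d$. It remains to estimate
\[
\Phi=\sum a_n\big(\beta_{B_n}\circ f^n-\mu(B_n)\big).
\]
Take $G=\frac12\big(\operatorname{sign}\Phi-\int\operatorname{sign}\Phi\,d\mu\big)$. Both $\Phi$ and $G$ have mean zero, so
\[
\|\Phi\|_1=2\int\Phi G\,d\mu=2\sum a_n\int g_n\beta_{B_n}\,d\mu .
\]
By Lemma~\ref{beta}, the terms in which $n$ is quiet for $\rho(r_n)$ contribute at most $C\sum r_n^{d+\delta_1}$. We group the other terms according to the value $\rho$ of $\rho(r_n)$. Each term is at most $Cr_n^d\le C\rho^{d-\kappa/6}$. By \eqref{count}, a group has at most $\rho^{-d+\kappa/3}$ terms. The sum of $\rho^{\kappa/6}$ over the small powers of $2$ is finite.
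\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\cE=\sum\mu(B_n)$. The left side is at most $2\cE$, so we may assume that $\cE$ is large. Let $r_n$ be the radius of $B_n$, which we may take to be at most the diameter of $M$. Put $Q=\cE^{1/(2d)}$ and $w_n=r_n/Q$. Define
\[
\varphi_n=\int_{B_n}\frac{1_{B(y,w_n)}}{\mu(B(y,w_n))}\,d\mu(y),
\]
where the balls $B(y,w_n)$ are taken in the metric used in the previous sections.

We have $\int\varphi_n\,d\mu=\mu(B_n)$. Outside the $w_n$-neighborhood of $\partial B_n$ we have $\varphi_n=(1+O(w_n))1_{B_n}$. On that neighborhood $\varphi_n$ is bounded, and the neighborhood has measure $O(w_nr_n^{d-1})$. Hence $\|\varphi_n-1_{B_n}\|_1\le C\mu(B_n)/Q$.

Each $\varphi_n$ is an average over $y\in B_n$ of the functions $1_{B(y,w_n)}$, multiplied by coefficients that are at most $CQ^d$. Also $\sum w_n^d\le C\cE Q^{-d}$. By Minkowski's inequality and Proposition~\ref{small}, the left side in the theorem is at most
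\[
\frac{C\cE}{Q}+CQ^d\Big(1+(\cE Q^{-d})^{1/2}+\cE Q^{-d-\delta_1}\Big).
\]
This is $O(\cE^{1-\delta})$ for $\delta=\min\{1,\delta_1\}/(4d)$.
\end{proof}

\section{Mixing, accessibility and shrinking targets}\label{s:ex}

We close with two examples that locate the theorem. Let $A$ be a hyperbolic automorphism of $\mathbb T^2$ and let $\varphi:\mathbb T^2\to\mathbb R$ be $C^{1+\alpha}$. Consider the skew product $(x,z)\mapsto(Ax,z+\varphi(x))$.

A closed $su$-path of $A$ lifts to an $su$-path that translates the fiber. The amount of the translation is continuous in the path, and it is linear and $C^1$-continuous in $\varphi$. The possible amounts form a subgroup of $\mathbb R$. If some small quadrilateral gives a nonzero amount, then shrinking it to a point shows that this subgroup is all of $\mathbb R$. We then call $\varphi$ \emph{nondegenerate}. This is an open condition, and it is satisfied by some smooth functions; see \cite{BW99}.

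The first example shows that the criteria of \cite{Dol,G07}, which need fast mixing, do not cover Theorem~\ref{main}. It uses the classical mechanism for slow mixing, a cocycle that is almost lattice valued \cite{Ru}. We include it only as an illustration.

\begin{proposition}\label{slow}
Let $0<\alpha<1$. There is $\varphi\in C^{1+\alpha}$ such that the map $f_\varphi(x,z)=(Ax,z+\varphi(x))$ of $\mathbb T^3$ is accessible, and so satisfies Theorem~\ref{main}, but does not have superpolynomial decay of correlations for Lipschitz observables.
\end{proposition}

\begin{proof}
Fix $\alpha<\beta<1$ and $\xi>0$ with $(1+\xi)(1+\alpha)<1+\beta$. Let $\varphi$ be smooth. The equation $A^*\omega-\omega=d\varphi$ for a $1$-form $\omega$ is solved by a geometric series in each eigendirection, and the solution is $\beta$-H\"older.

Divide $\mathbb T^2$ into squares of small side $a$. Let $\psi$ be affine on each square, with differential equal to the value of $\omega$ at its center. The squares and their preimages under $A$ cut the torus into convex polygons. On each polygon, the function $u=\varphi-\psi\circ A+\psi$ has first derivative $O(a^\beta)$ and second derivative $O(1)$. Put $q=\lceil a^{-1-\beta}\rceil$. Then there is a function $\bar u$, constant on each polygon and with values in $q^{-1}\mathbb Z$, such that $|u-\bar u|\le Ca^{1+\beta}$.

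Put $h=a^{1+\xi}$. Let $\chi$ be a smooth cutoff that vanishes within distance $h$ of the edges, equals $1$ beyond distance $3h$, and has $i$-th derivatives $O(h^{-i})$. The function $\Delta=\chi(\bar u-u)$ is smooth, and
\[
\|\Delta\|_{C^{1+\alpha}}\le Ca^{1+\beta}h^{-1-\alpha}\to0\qquad(a\to0).
\]
The function $\Phi=e^{2\pi iq(z-\psi(x))}$ satisfies $\Phi\circ f_{\varphi+\Delta}=\Phi$ outside a set of measure $O(a^\xi)$. So $\chi\Phi$ has mean zero, Lipschitz norm $O(a^{-2})$, and autocorrelation of modulus at least $1/2$ at time $\lfloor a^{-\xi/2}\rfloor$.

For each $N$, consider the $\varphi$ for which some Lipschitz function of norm $1$ and mean zero has autocorrelation of modulus greater than $n^{-9/\xi}$ at some time $n>N$. This set is open in the closure of $C^\infty$ in $C^{1+\alpha}$, and we have shown that it is dense there. By Baire's theorem, some nondegenerate $\varphi$ lies in all these sets.
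\end{proof}

The second example shows that accessibility cannot be weakened to essential accessibility, although the latter is enough for the K-property \cite{BW}. Essential accessibility means that every measurable union of accessibility classes has measure $0$ or $1$. The example is a variant of the skew products in \cite{GRS}.

\begin{proposition}
There is a smooth, volume preserving, essentially accessible partially hyperbolic map with isometric center for which \eqref{loglaw} fails at every $y$.
\end{proposition}

\begin{proof}
Let $\varphi$ be smooth and nondegenerate, and let $\varpi$ be a Liouville number. On $\mathbb T^2\times\mathbb T^2$ put
\[
f(x,z)=\big(Ax,\ z+\varphi(x)(1,\varpi)\big).
\]
The accessibility classes are the products of $\mathbb T^2$ with the orbits of the linear flow in direction $(1,\varpi)$. This flow is ergodic, so $f$ is essentially accessible.

For each $N$ there are integers $p$ and $q>N$ with $|q\varpi-p|\le q^{-N}$. The function $qz_2-pz_1$ (mod $1$) changes by $O(q^{-N})$ at each iterate. For a small constant $c_0$, it varies by less than $1/10$ on $B=B(y,c_0/q)$. Hence $\tau_B\ge C^{-1}q^N$ on a set of measure at least $1/2$. Letting $N\to\infty$, we find that the upper limit in \eqref{loglaw} is infinite on a set of measure at least $1/2$.
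\end{proof}

\begin{remark}
When $\dim E^c\ge2$, near conformality is more restrictive than the center bunching condition of \cite{BW}. We have not proved Theorem~\ref{main} under that weaker condition. Near conformality is used to keep the packets regular in Lemma~\ref{leg}, and to obtain \eqref{neutral} when no orbit segment strongly expands the whole center. Our method also does not give the square root error term known for expanding maps \cite{Ph}.
\end{remark}

\end{document}
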